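\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}

\title{Gradient Fields, Extremal Length, and the Recurrence of Random Walk in a Non-Gaussian Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Give the edge $\{u,v\}$ of $\Z^2$ the conductance $e^{\gamma(\varphi(u)+\varphi(v))}$. When $\varphi$ is the Gaussian free field, Biskup, Ding and Goswami \cite{BDG20} showed that, for every $\gamma>0$, effective resistances at distance $N$ grow like $N^{o(1)}$ and the associated random walk is recurrent. They posed the problem of proving such resistance estimates when $\varphi$ is a gradient field with a uniformly convex interaction.

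\medskip
\noindent We solve this problem for every $\gamma>0$. The logarithm of the resistance from the origin to distance $N$ has order $\sqrt{\log N}$, it obeys a law of the iterated logarithm up to constants, and the walk is almost surely recurrent. The main step is a Russo--Seymour--Welsh theorem for extremal length that requires only symmetry and concentration. It uses no independence, Markov property or positive association.
\end{abstract}

\tableofcontents

\section{Introduction}

A random walk in a random potential prefers to step towards higher values of the potential. In one dimension, when the potential is itself a random walk, this is Sinai's model \cite{Si82}. In two dimensions the natural potentials are random surfaces with logarithmic correlations, for which physicists predicted anomalous diffusion and a freezing transition \cite{CLD01}. The walk is reversible, so it can be studied through an electrical network. The difficulty is that the conductances in a box of side $N$ differ by powers of $N$.

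One expects the large-scale behavior to be insensitive to the microscopic law of the surface. The standard test of this expectation is the class of gradient, or Ginzburg--Landau, fields. In these the quadratic energy of the Gaussian free field is replaced by $\sum V(\varphi(u)-\varphi(v))$, with $V$ uniformly convex. Their large-scale averages are asymptotically Gaussian \cite{NS97}. An effective resistance, however, depends on all scales down to that of the lattice, and a central limit theorem does not determine it.

For the Gaussian free field, Biskup, Ding and Goswami proved that resistances are subpolynomial and that the walk is recurrent \cite[Theorems 1.1 and 1.4]{BDG20}. Ding and Wang later proved tightness of resistances and walks in a version of the Gaussian model at small $\gamma$ \cite{DW24}. Armstrong, Bou-Rabee and Kuusi constructed a scaling limit for a continuum diffusion in a log-correlated potential \cite{ABK26}. Section 1.3 of \cite{BDG20} asks for an analogue of the resistance theorem of that paper for uniformly convex gradient fields, and observes that the necessary concentration is available there. What is lost is the decomposition of the free field into independent pieces, on which their duality and multiscale arguments rely. We know of no earlier subpolynomial bound, and no proof of recurrence, for this model with non-quadratic $V$.

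In this paper we prove both. Theorem \ref{thm:general} bounds resistances by $e^{O(\sqrt{\log N})}$ for every potential that is symmetric and concentrates at least as well as a free field. Theorem \ref{thm:gradient} shows that this order is exact for gradient fields, describes the almost sure growth of the resistance to infinity, and gives recurrence. It also bounds the return probability at time $2T$ above by $T^{-1+o(1)}$. We obtain the matching lower bound only along a sequence of times, and we do not study exit times or scaling limits.

Our formulation of extremal length follows the work of Binder and Pechersky on tilings of rectangles \cite[Section 3]{BP24}. They estimate voltages in planar networks whose individual conductances are uncontrolled. They express the quantity of interest as an extremal length, pass to the dual family of curves, and compare the length and the area of a metric in an annulus that those curves must cross. Our argument has similar ingredients, together with sign symmetry of the potential. Duality controls the extremal length of a square. Two crossings that end close together are joined through a small annulus. Since disjoint annuli have to share the area of any metric, offering $k$ possible junctions divides the cost of a junction by $k$. This gain prevents errors from accumulating from one scale to the next.

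Several other ideas are borrowed. The landing height $\alpha_n$ and the two gluing constructions of Section \ref{sec:circuits} are adapted from Tassion's work on percolation \cite{Ta16}. They were first applied to resistances in \cite{BDG20}, where approximate self-duality is also used. The general crossing theorem of K\"ohler-Schindler and Tassion \cite{KST23} concerns connectivity and assumes positive association. Concentration was used as a substitute for positive association in level-set percolation by Muirhead, Rivera and Vanneuville \cite{MRV23}. The two-sided shift in Section \ref{sec:growth} is the one used by Pfister \cite{Pf81} to prove the Mermin--Wagner theorem.

\subsection{Organization}

The argument proceeds as follows.
\begin{itemize}
\item Section \ref{sec:prelim} collects the facts we need about extremal length and gradient fields. It ends with the statements of Theorems \ref{thm:general} and \ref{thm:gradient}.
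\item Section \ref{sec:rsw} contains the crossing theorem. We find circuits of small extremal length on a sufficiently dense set of scales, and then reach every scale by a Peierls argument.
\item Section \ref{sec:upper} assembles these crossings into paths and proves Theorem \ref{thm:general}.
\item Section \ref{sec:growth} shifts the field independently on well-separated scales and proves Theorem \ref{thm:gradient}.
\end{itemize}
Two standard lemmas are proved in the appendix.

\section{Preliminaries}
\label{sec:prelim}

We write $|x|$ for the $\ell^\infty$ norm and $B_n=[-n,n]^2\cap\Z^2$. Rectangles have integer corners and sides parallel to the axes, and are identified with the subgraphs of $\Z^2$ that they induce.

\subsection{Extremal Length and Planar Duality}

Let $c(e)>0$ be conductances on the edges of $\Z^2$. A \textbf{family} $\Gamma$ is a nonempty finite collection of nonempty finite sets of edges. For a finitely supported \textbf{metric} $\rho\geq0$ on the edges, put
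\[
\ell_\rho(\Gamma)=\min_{\omega\in\Gamma}\sum_{e\in\omega}\rho(e),\qquad
A(\rho)=\sum_e c(e)\rho(e)^2,\qquad
\lambda(\Gamma)=\lambda_c(\Gamma)=\sup_{\rho\neq0}\frac{\ell_\rho(\Gamma)^2}{A(\rho)}.
\]
The number $\lambda(\Gamma)$ is the \textbf{extremal length} of $\Gamma$. It is decreasing and homogeneous of degree $-1$ in $c$, and $\lambda(\Gamma)\leq\sum_{e\in\omega}1/c(e)$ for each $\omega\in\Gamma$.

We use two classical theorems. Let $S,T$ be disjoint vertex sets in a finite connected graph. First, the extremal length of the paths from $S$ to $T$ is the effective resistance between $S$ and $T$ \cite{Du62}. Second, a \textbf{cut} is a set of edges containing an edge of each such path, and blocking duality \cite{ACFP19} states that
\begin{equation}\label{eq:blocking}
\lambda_c(\text{paths})\,\lambda_{1/c}(\text{cuts})=1 .
\end{equation}

We say that $\Gamma$ is \textbf{covered} by $\Gamma_1,\dots,\Gamma_J$ if each member of $\Gamma$ contains a member of some $\Gamma_i$. We say that $\Gamma$ is \textbf{glued} from $\Gamma_1,\dots,\Gamma_J$ if $\omega_1\cup\dots\cup\omega_J$ contains a member of $\Gamma$ for every choice of $\omega_i\in\Gamma_i$.

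\begin{lem}\label{lem:rules}
\begin{enumerate}
\item[(a)] If $\Gamma$ is covered by $\Gamma_1,\dots,\Gamma_J$, then $\lambda(\Gamma)^{-1}\leq\sum_i\lambda(\Gamma_i)^{-1}$.
\item[(b)] If $\Gamma$ is glued from $\Gamma_1,\dots,\Gamma_J$, then $\lambda(\Gamma)^{1/2}\leq\sum_i\lambda(\Gamma_i)^{1/2}$.
\item[(c)] Suppose that for each $i=1,\dots,k$ the family $\Gamma$ is glued from $\Gamma_i,\Gamma_i',O_i$, and that no edge is used by two of the $O_i$. Then
\[
\lambda(\Gamma)^{1/2}\leq\max_i\Big(\lambda(\Gamma_i)^{1/2}+\lambda(\Gamma_i')^{1/2}+\big(\lambda(O_i)/k\big)^{1/2}\Big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take $\rho_i$ with $\ell_{\rho_i}(\Gamma_i)=1$ and $A(\rho_i)=1/\lambda(\Gamma_i)$, and test $\Gamma$ with $(\sum_i\rho_i^2)^{1/2}$. For (b), note that $\ell_\rho(\Gamma)\leq\sum_i\ell_\rho(\Gamma_i)$. For (c), fix $\rho$. For some $i$, the restriction of $\rho$ to the edges used by $O_i$ has area at most $A(\rho)/k$. Then $\ell_\rho(O_i)^2\leq\lambda(O_i)A(\rho)/k$, and we conclude as in (b).
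\end{proof}

The next lemma allows us to use duality without leaving the primal lattice.

\begin{lem}\label{lem:duality}
Let $Q=[0,w]\times[0,h]$ with $w,h\geq1$. Let $\mathrm{LR}$ and $\mathrm{TB}$ be the families of its left-right and top-bottom crossings. Let $\Theta$ be the largest ratio of the conductances of two edges of $Q$ with a common endpoint. Then
\[
(49\Theta)^{-1}\leq\lambda_c(\mathrm{LR})\,\lambda_{1/c}(\mathrm{TB})\leq49\Theta .
\]
\end{lem}
\begin{proof}
Say that two edges touch if they have a common endpoint. An edge touches at most seven edges, itself included. Let $\Gamma,\Gamma'$ be families in $Q$, and suppose that for each $\omega'\in\Gamma'$ there is an $\omega\in\Gamma$ each of whose edges touches an edge of $\omega'$. Given $\rho$ on $Q$, let $\rho'(e)$ be the sum of $\rho$ over the edges touching $e$. Then $\ell_{\rho'}(\Gamma')\geq\ell_\rho(\Gamma)$ and $A(\rho')\leq49\Theta A(\rho)$. Hence $\lambda(\Gamma)\leq49\Theta\lambda(\Gamma')$, for either $c$ or $1/c$.

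This applies in both directions to $\mathrm{TB}$ and the family of cuts between the left and right sides. The edges of $Q$ touching a top-bottom crossing form a cut. Conversely, given a cut, there is a path of the dual lattice from height $-\frac12$ to height $h+\frac12$ that crosses only edges of the cut. Translate it by $(\frac12,\frac12)$ and delete its last step. The result is a top-bottom crossing of $Q$, each of whose edges touches an edge of the cut. Now apply \eqref{eq:blocking}.
\end{proof}

\subsection{Random Potentials and Gradient Fields}

For $\psi:\Z^2\to\R$ and a finite set $A$, let $\overline\psi_A$ be the average of $\psi$ over $A$. Let $\|\nabla\psi\|_A$ be the $\ell^2$ norm of its increments along the edges within $A$. A function $F$ of $\psi$ is \textbf{$L$-Lipschitz on $A$} if
\[
|F(\psi)-F(\psi')|\leq L\|\nabla(\psi-\psi')\|_A\qquad\text{for all }\psi,\psi'.
\]
We omit $A$ when this holds for some finite set. A quantity defined for fields that vanish at the origin is extended to all fields by evaluating it at $\psi-\psi(0)$.

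A random field $\varphi:\Z^2\to\R$ with $\varphi(0)=0$ is an \textbf{admissible potential} if it has the following two properties.
\begin{itemize}
\item[(S)] The fields $-\varphi$ and $\varphi\circ g-\varphi(g(0))$ have the law of $\varphi$, for every graph automorphism $g$ of $\Z^2$.
\item[(C)] There is a constant $\kappa$ such that every $L$-Lipschitz $F$ is integrable and satisfies
\[
\P\big(|F(\varphi)-\E F(\varphi)|>t\big)\leq2e^{-t^2/(2\kappa L^2)}\qquad(t\geq0).
\]
\end{itemize}
In particular, $\E\varphi(x)=0$ for all $x$.

Now let $V\in C^2(\R)$ be even, with $0<c_-\leq V''\leq c_+<\infty$. On the torus $(\Z/n\Z)^2$, consider the field that vanishes at the origin and has density proportional to $\exp(-\sum_{\{u,v\}}V(\varphi(u)-\varphi(v)))$. A \textbf{gradient field} with interaction $V$ is a local weak limit of these fields along a sequence $n\to\infty$. This is the zero-tilt Gibbs state of Funaki and Spohn \cite{FS97}, pinned at the origin. A quadratic $V$ gives the Gaussian free field. Gradient fields are admissible, with $\kappa=1/c_-$ (Lemma \ref{lem:gibbs}).

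Fix $\gamma>0$. From now on the conductances are
\[
c(\{u,v\})=e^{\gamma(\varphi(u)+\varphi(v))}.
\]
Given $\varphi$, the walk $(X_t)$ jumps from $u$ to a neighbor $v$ with probability $c(\{u,v\})/\pi(u)$, where $\pi(u)=\sum_{v\sim u}c(\{u,v\})$. Its law when started at the origin is denoted by $P_\varphi$. Let $R_{B_N}(u,v)$ be the effective resistance between $u$ and $v$ in the network $B_N$. Let $R_N$ be the effective resistance between the origin and $\Z^2\setminus B_N$. The \textbf{aspect ratio} of a rectangle is its longer side divided by its shorter side. We can now state our results.

\begin{thm}\label{thm:general}
Let $\varphi$ be an admissible potential and let $\gamma>0$. There are $C,c>0$, depending only on $\gamma$ and $\kappa$, such that the following hold for all $N\geq3$ and $t\geq0$.
\begin{enumerate}
\item[(a)] If $Q\subseteq B_N$ is a rectangle of aspect ratio at most $8$, and $R_Q$ is the resistance in $Q$ between either pair of opposite sides, then
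\[
\P\big(|\log R_Q|\geq t\sqrt{\log N}\big)\leq Ce^{-ct^2}.
\]
\item[(b)] For all distinct $u,v\in B_N$,
\[
\P\big(\log R_{B_N}(u,v)\geq t\sqrt{\log N}\big)\leq Ce^{-ct^2}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:gradient}
Let $\varphi$ be a gradient field and let $\gamma>0$. There are $C,c>0$, depending only on $\gamma,c_-,c_+$, such that the following hold.
\begin{enumerate}
\item[(a)] For $N\geq3$, $t\geq0$ and $(\log N)^{-1/2}\leq\eta\leq1$,
\[
\P\big(\log R_N\geq t\sqrt{\log N}\big)\leq Ce^{-ct^2},\qquad
\P\big(\log R_N\leq\eta\sqrt{\log N}\big)\leq C\eta^c .
\]
\item[(b)] Almost surely,
\[
c\leq\limsup_{N\to\infty}\frac{\log R_N}{\sqrt{\log N\,\log\log\log N}}\leq C .
\]
\item[(c)] Almost surely,
\[
\log R_N\geq\frac{\sqrt{\log N}}{(\log\log N)^{C}}\ \text{ for all large }N,\qquad
\log R_N\leq\frac{\sqrt{\log N}}{(\log\log N)^{c}}\ \text{ for infinitely many }N.
\]
\item[(d)] Almost surely the walk is recurrent, and for all large $T$,
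\[
P_\varphi(X_{2T}=0)\leq T^{-1}e^{C\sqrt{\log T\,\log\log\log T}}.
\]
Consequently $\limsup_{T\to\infty}\log P_\varphi(X_{2T}=0)/\log T=-1$.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{thm:general}(b) is the analogue of the tail bound in \cite[Theorem 1.4]{BDG20}, without the prefactor $\log N$ that appears there. The arXiv version of that theorem also states an almost sure lower bound with the correction $(\log\log\log N)^{1/2}$. The second half of Theorem \ref{thm:gradient}(c), which applies to the free field too, shows that a power of $\log\log N$ is needed instead. Informally, $\log R_N$ follows the one-sided maximum of a random walk, which is occasionally much smaller than the two-sided maximum.
\end{rem}

\begin{rem}
Theorem \ref{thm:general} also covers every centered Gaussian field with stationary increments whose spectral measure has the symmetries of the lattice and a density at most a constant times $|\xi|^{-2}$ on $[-\pi,\pi]^2$. Indeed, the covariance operator of its increments is bounded on $\ell^2$, which gives (C). No condition on the sign of the correlations is needed.
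\end{rem}

Below, $C$ and $c$ denote positive constants that depend only on the parameters in these theorems and may change from line to line. Numbered constants are fixed.

\section{A Crossing Theorem for Extremal Length}
\label{sec:rsw}

In this section and the next, $\varphi$ is an admissible potential, $N\geq3$ is fixed, and
\[
s=\sqrt{\log N}.
\]
All families lie in $B_{8N}$. Our goal is to show that rectangles have extremal length at most $e^{Cs}$ in the long direction.

\subsection{Expected Logarithmic Extremal Length}

Set $r(\Gamma)=\E\log\lambda(\Gamma)$. Adding a constant $a$ to the field subtracts $2\gamma a$ from $\log\lambda(\Gamma)$. Since $\varphi$ is centered, (S) therefore gives $r(g\Gamma)=r(\Gamma)$ for every automorphism $g$.

Adding a function $\psi$ to the field changes $\log\lambda(\Gamma)$ by at most $2\gamma\max|\psi|$, the maximum being taken over the vertices used by $\Gamma$. By Lemma \ref{lem:averages}, $\log\lambda(\Gamma)$ is $Cs$-Lipschitz, so
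\begin{equation}\label{eq:conc}
\P\big(|\log\lambda(\Gamma)-r(\Gamma)|>ts\big)\leq2e^{-ct^2}.
\end{equation}
In particular, if $\log\lambda(\Gamma)\leq a$ with probability at least $\frac12$, then $r(\Gamma)\leq a+Cs$. Let $L(w,h)$ be the family of left-right crossings of $[0,w]\times[0,h]$.

\begin{lem}\label{lem:calculus}
Let $J\leq30$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is covered by $\Gamma_1,\dots,\Gamma_J$, then $\min_i r(\Gamma_i)\leq r(\Gamma)+Cs$.
\item[(b)] If $\Gamma$ is glued from $\Gamma_1,\dots,\Gamma_J$, then $r(\Gamma)\leq\max_i r(\Gamma_i)+Cs$.
\item[(c)] In the setting of Lemma \ref{lem:rules}(c), suppose that $r(\Gamma_i),r(\Gamma_i')\leq a$ and $r(O_i)\leq b$ for all $i$. Then
\[
r(\Gamma)\leq\max(a,\,b-\log k)+Cs,
\]
where $C$ does not depend on $k$.
\item[(d)] For $1\leq w,h\leq8N$, we have $|r(L(w,h))+r(L(h,w))|\leq Cs$. In particular, $|r(L(h,h))|\leq Cs$.
\end{enumerate}
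\end{lem}
\begin{proof}
By \eqref{eq:conc}, $\E\max_{i\leq J}|\log\lambda(\Gamma_i)-r(\Gamma_i)|\leq Cs$. Thus (a) and (b) follow from Lemma \ref{lem:rules}.

For (c), choose $t$ so that the bound in \eqref{eq:conc} is $\frac1{12}$. Retain the index $i$ if each of $\log\lambda(\Gamma_i)$, $\log\lambda(\Gamma_i')$ and $\log\lambda(O_i)$ is within $ts$ of its mean. Each index is retained with probability at least $\frac34$. By Markov's inequality, with probability at least $\frac12$ we retain at least $k/2$ indices. On that event, Lemma \ref{lem:rules}(c) applied to the retained indices gives $\log\lambda(\Gamma)\leq\max(a,b-\log k)+Cs$. The same bound for $r(\Gamma)$ follows from \eqref{eq:conc}.

For (d), take logarithms and expectations in Lemma \ref{lem:duality}. By (S), $1/c$ has the law of $c$. Moreover, $\log\Theta$ is at most $2\gamma$ times the largest absolute increment of $\varphi$ along an edge of $B_{8N}$. This is a maximum of $O(N^2)$ centered $1$-Lipschitz variables, so $\E\log\Theta\leq Cs$.
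\end{proof}

\subsection{Circuits on a Dense Set of Scales}
\label{sec:circuits}

Let $O_m(z)$ be the family of cycles in $z+B_{8m}$ that avoid $z+(-3m,3m)^2$ and surround $z$. Put
\[
D(m)=r(O_m(0)).
\]
For $n\leq N$ we have
\begin{equation}\label{eq:tocircuit}
D(n)\leq\max\big(r(L(6n,5n)),\,0\big)+Cs .
\end{equation}
Indeed, $L(16n,5n)$ is glued from eleven translates of $L(6n,5n)$, spaced $n$ apart, and the vertical crossings of the ten squares in which consecutive translates overlap. In turn, $O_n(0)$ is glued from four copies of $L(16n,5n)$. Now use Lemma \ref{lem:calculus}(b) and (d).

Following \cite{Ta16}, we record where the crossings of a square land. For integers $0\leq a\leq b\leq n\leq2N$, let $H_n(a,b)$ be the family of paths in $B_n$ from its left side to $\{n\}\times[a,b]$. The left-right crossings of $B_n$ are covered by $H_n(0,n)$ and its reflection. Also, $H_n(0,n)$ is covered by $H_n(0,a)$ and $H_n(a+1,n)$. By Lemma \ref{lem:calculus}(a) and (d), there is a constant $C_0$ such that
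\[
r(H_n(0,n))\leq C_0s,\qquad
\min\big\{r(H_n(0,a)),\,r(H_n(a+1,n))\big\}\leq C_0s\quad(0\leq a<n).
\]
Let $\alpha_n$ be the least $a\geq0$ with $r(H_n(0,a))\leq C_0s$. Then $\alpha_n\leq n$ and
\begin{equation}\label{eq:alpha}
r(H_n(0,\alpha_n))\leq C_0s,\qquad r(H_n(\alpha_n,n))\leq C_0s .
\end{equation}

There are two ways to extend these crossings. The first needs $\alpha_n$ to grow slowly. The second needs it to be small, and uses circuits on a lower scale.

\begin{lem}\label{lem:twocases}
There is a constant $C_1$ such that $D(1)\leq C_1s$ and the following hold for $n\leq N$.
\begin{enumerate}
\item[(a)] If $\alpha_{2n}\leq4\alpha_n$, then $D(n)\leq C_1s$.
\item[(b)] If $m\geq1$ is an integer with $\alpha_{2n}\leq m$ and $17m\leq n$, then
\[
D(n)\leq\max\Big(D(m)-\log\frac{n}{17m},\,0\Big)+C_1s.
\]
\end{enumerate}
\end{lem}
\begin{proof}
The bound on $D(1)$ follows by considering one fixed cycle. By \eqref{eq:tocircuit}, in each of the two cases it is enough to estimate $r(L(6n,5n))$.

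\medskip\noindent\textbf{Case (a).} Write $\beta=\alpha_n$. Choose one member from each of the four reflections of $H_n(\beta,n)$ in the coordinate axes, together with a vertical crossing of $B_n$. Their union $K$ is a connected subset of $B_n$. It meets all four segments $\{\pm n\}\times[\beta,n]$ and $\{\pm n\}\times[-n,-\beta]$.

The interval $[0,\alpha_{2n}]$ is a union of two intervals with integer endpoints and length at most $2\beta$. By \eqref{eq:alpha} and Lemma \ref{lem:calculus}(a), one of them, say $[a,b]$, satisfies $r(H_{2n}(a,b))\leq Cs$. Put $y=\min(0,\beta-b)$. Then $-2n\leq y\leq0$ and $[a+y,b+y]\subseteq[-\beta,\beta]$.

A member $\omega$ of $H_{2n}(a,b)+(-n,y)$ lies in $[-3n,n]\times[y-2n,y+2n]$ and joins the line $x_1=-3n$ to $\{n\}\times[-\beta,\beta]$. We claim that it meets $K$. Extend $\omega$ to infinity by a horizontal ray going to the left, which misses $B_n$. The extended curve lies in the half-plane $x_1\leq n$ and joins infinity to a point of $\{n\}\times[-\beta,\beta]$. In the same half-plane, $K$ joins $\{n\}\times[\beta,n]$ to $\{n\}\times[-n,-\beta]$. By planarity they meet.

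Likewise, each member $\omega'$ of the mirror image of this family in the vertical axis meets $K$. So $\omega\cup K\cup\omega'$ contains a left-right crossing of $[-3n,3n]\times[y-2n,y+3n]$. We have glued this crossing from seven families, each with $r\leq Cs$. Hence $r(L(6n,5n))\leq Cs$.

\medskip\noindent\textbf{Case (b).} Let $k=\lceil n/(17m)\rceil$ and $z_i=(0,17mi)$ for $0\leq i<k$, so that $17mi<n$. Let
\[
\Gamma_i=H_{2n}(0,\alpha_{2n})+(-2n,0)+z_i,
\]
let $\Gamma_i'$ be its mirror image in the vertical axis, and let $O_i=O_m(z_i)$. A member of $\Gamma_i$ or $\Gamma_i'$ starts outside $z_i+B_{8m}$ and ends in $z_i+B_m$. It therefore meets every member of $O_i$.

For each $i$, then, the left-right crossings of $[-4n,4n]\times[-2n,3n]$ are glued from $\Gamma_i,\Gamma_i',O_i$. The squares $z_i+B_{8m}$ are disjoint. By \eqref{eq:alpha} and Lemma \ref{lem:calculus}(c),
\[
r(L(6n,5n))\leq r(L(8n,5n))\leq\max\big(C_0s,\,D(m)-\log k\big)+Cs. \qedhere
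\]
\end{proof}

Call a power of two $m\leq N$ a \textbf{good scale} if $D(m)\leq C_1s$. The term $-\log(n/(17m))$ in Lemma \ref{lem:twocases}(b) lets us pass from one good scale to another without increasing $C_1$.

\begin{prop}\label{prop:goodscales}
For every real $x\in[1,N]$ there is a good scale $m$ with $e^{-Cs}x\leq m\leq x$.
\end{prop}
\begin{proof}
Let $p$ be the least integer with $2^p\geq17e^{C_1s}$. Since $1$ is good, there is a largest good scale $m\leq x$. Suppose that $2^{2p+1}m\leq x$, and put $n=2^pm$.

If $\alpha_{2n}\leq m$, then Lemma \ref{lem:twocases}(b) gives $D(n)\leq C_1s$, contradicting the maximality of $m$. Hence $\alpha_{2n}/(2n)>2^{-p-1}$.

None of the $p+1$ scales $n'=2n,4n,\dots,2^{p+1}n$ is good, since they all lie in $(m,x]$. By Lemma \ref{lem:twocases}(a), each of them satisfies
\[
\frac{\alpha_{2n'}}{2n'}>2\,\frac{\alpha_{n'}}{n'}.
\]
Multiplying these inequalities gives $\alpha_{2^{p+2}n}>2^{p+2}n$, which is impossible. Therefore $x<2^{2p+1}m\leq e^{Cs}m$.
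\end{proof}

\subsection{Crossings on All Scales}

To cross a rectangle on an arbitrary scale we may need $e^{Cs}$ circuits on a good scale. A union bound over all of them would cost $s^{3/2}$ in the exponent. Instead we go around the bad ones. For a rectangle $Q$, let $\Gamma_Q$ be its family of crossings in the long direction. For a square, choose either direction.

\begin{prop}\label{prop:rsw}
If $Q\subseteq B_N$ has aspect ratio at most $8$, then
\[
\P\big(\log\lambda(\Gamma_Q)+2\gamma\overline\varphi_Q>Cs\big)\leq Ce^{-s}.
\]
\end{prop}
\begin{proof}
The variable in question is unchanged when a constant is added to the field. By (S), we may take $Q=[0,w]\times[0,h]$ with $h\leq w\leq\min(8h,2N)$.

\medskip\noindent\textbf{Case 1: $h<100s$.} Using the bottom side of $Q$ as a crossing, the variable is at most $\log w+2\gamma\max_{x\in Q}|\varphi(x)-\overline\varphi_Q|$. The maximum is over $O(s^2)$ centered variables, each $C\sqrt s$-Lipschitz by Lemma \ref{lem:averages}. A union bound finishes this case.

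\medskip\noindent\textbf{Case 2: $h\geq100s$.} By Proposition \ref{prop:goodscales}, there is a good scale $m$ with $100s\leq h/m\leq e^{Cs}$. Consider the sites $z\in6m\Z^2$ with
\[
0\leq z_1<w+6m,\qquad 8m\leq z_2\leq h-8m.
\]
They form a grid with $k\geq h/(10m)\geq s$ rows and at most $16k$ columns. In particular there are at most $e^{Cs}$ sites. Put $S_z=z+B_{8m}$ and
\[
Y_z=\log\lambda(O_m(z))+2\gamma\overline\varphi_{S_z}.
\]
Then $\E Y_z=D(m)\leq C_1s$, and $Y_z$ is $Cs$-Lipschitz on $S_z$. An edge lies in at most nine of the $S_z$. By Cauchy--Schwarz, the sum of $Y_z$ over any $k$ distinct sites is $Cs\sqrt k$-Lipschitz.

Call $z$ bad if $Y_z>(C_1+t)s$. By (C), we can fix the constant $t$ so large that any $k$ given sites are all bad with probability at most $2\cdot100^{-k}$. Suppose there is no nearest-neighbor path of sites that are not bad from the first column to the last. Then there is a self-avoiding path of $k$ bad sites, with diagonal steps allowed, starting in the bottom row. This has probability at most
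\[
16k\cdot8^k\cdot2\cdot100^{-k}\leq Ce^{-s}.
\]

Next, $Q$ and all the $S_z$ lie in $[-h,w+h]\times[0,h]$. By Lemma \ref{lem:averages}, the centered variable $\overline\varphi_{S_z}-\overline\varphi_Q$ is $C\sqrt{\log(h/m)}$-Lipschitz, and hence $C\sqrt s$-Lipschitz. By a union bound over the sites, all these variables are at most $Cs$ in absolute value, except with probability $Ce^{-s}$.

Outside the two exceptional events, there is a path of sites from the first column to the last along which
\[
\log\lambda(O_m(z))+2\gamma\overline\varphi_Q\leq Cs.
\]
Let $z,z'$ be consecutive sites on this path, and take any members of $O_m(z)$ and $O_m(z')$. The closed regions they bound intersect, because they contain $z+B_{3m}$ and $z'+B_{3m}$. Neither region contains the other, because $z'+B_{3m}\not\subseteq S_z$ and $z+B_{3m}\not\subseteq S_{z'}$. So the two cycles meet.

It follows that $\Gamma_Q$ is glued from the families $O_m(z)$ along the path. There are at most $e^{Cs}$ of them, and Lemma \ref{lem:rules}(b) completes the proof.
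\end{proof}

\section{Resistances Between Points}
\label{sec:upper}

To reach a single vertex we need a crossing on each of about $\log N$ scales. Proposition \ref{prop:rsw} is strong enough for a union bound over these scales, so only the averages of the field remain to be controlled.

\begin{lem}\label{lem:chain}
Let $u,v\in B_N$. Let $\mathcal Q$ be a collection of at most $10s^2$ rectangles in $B_N$. Suppose that each has aspect ratio at most $8$, and that its $\ell^\infty$ distance from $\{u,v\}$ is at most its shorter side. If $\Gamma$ is glued from the families $\Gamma_Q$, $Q\in\mathcal Q$, and at most two fixed edges, then $r(\Gamma)\leq Cs$.
\end{lem}
\begin{proof}
We may assume that $N$ is large, since $\lambda(\Gamma)$ is at most the sum of $1/c(e)$ over the edges of $B_{8N}$.

For $x\in\{u,v\}$ and $0\leq j\leq\log_2(36N)$, let $M_j(x)$ be the average of $\varphi$ over $x+B_{2^j}$. By Lemma \ref{lem:averages}, $M_i(x)-M_j(x)$ is $C\sqrt{|i-j|}$-Lipschitz and $M_0(x)$ is $Cs$-Lipschitz. These variables are centered. Dudley's inequality for processes with sub-Gaussian increments \cite[Theorem 8.1.3]{Ve18} gives $\E\max_j|M_j(x)|\leq Cs$.

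A rectangle $Q\in\mathcal Q$ with shorter side $h$ lies in $x+B_{2^j}$ for some $x\in\{u,v\}$ and some $j$ with $9h\leq2^j<18h$. The difference $\overline\varphi_Q-M_j(x)$ is then centered and $C$-Lipschitz. Hence $\E\max_{Q\in\mathcal Q}|\overline\varphi_Q|\leq Cs$. Also, $\E|\log c(e)|\leq Cs$ for each of the fixed edges.

By Proposition \ref{prop:rsw}, a union bound and Markov's inequality, with probability at least $\frac12$ every piece has extremal length at most $e^{Cs}$. Now apply Lemma \ref{lem:rules}(b) and \eqref{eq:conc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}
By \eqref{eq:conc}, it suffices to bound the expectations.

\medskip\noindent\textbf{Part (a).} Lemma \ref{lem:chain}, applied to a single rectangle, gives $r(\Gamma_Q)\leq Cs$. A long crossing of $Q$ contains a crossing of a square, so $r(\Gamma_Q)\geq-Cs$ by Lemma \ref{lem:calculus}(d). The same lemma then gives $|r|\leq Cs$ for the crossings in the short direction.

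\medskip\noindent\textbf{Part (b).} Choose $J$ with $2^{J+1}\leq N<2^{J+2}$. One of the four squares of side $N$ with a corner at $u$ lies in $B_N$. In coordinates in which this square is $[0,N]^2$ and $u$ is the origin, put
\[
P_j=[0,2^{j+1}]\times[0,2^j],\qquad P_j'=[0,2^j]\times[0,2^{j+1}]\qquad(0\leq j\leq J).
\]
A long crossing of $P_j$ meets every long crossing of $P_j'$ and of $P_{j+1}'$. A long crossing of $P_0$ meets the edge from $(0,0)$ to $(0,1)$. Thus these crossings and this edge form a connected set containing $u$. Make the same construction at $v$.

Finally, take the horizontal strip of height $2^J$ across $B_N$ that contains the rectangle $P_J$ at $u$. Take also the vertical strip of width $2^J$ across $B_N$ that contains the rectangle $P_J'$ at $v$. Both have aspect ratio less than $8$. A long crossing of the first meets the crossing of $P_J'$ at $u$. A long crossing of the second meets the crossing of $P_J$ at $v$. The two strip crossings also meet each other.

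The paths from $u$ to $v$ in $B_N$ are therefore glued from two edges and the long crossings of $4J+6\leq10s^2$ rectangles. Lemma \ref{lem:chain} gives $\E\log R_{B_N}(u,v)\leq Cs$.
\end{proof}

\section{Growth of the Resistance to Infinity}
\label{sec:growth}

We now let $\varphi$ be a gradient field. Theorem \ref{thm:general} allows an error of order $\sqrt{\log N}$ on scale $N$. A shift of the field by this amount has bounded energy, so it can overcome the error with a probability that is bounded below. To obtain almost sure statements, we make such shifts independently on many scales.

\subsection{Independent Shifts}

Put $n_j=2^{4^j}$, so that $\sqrt{\log n_j}$ is a constant multiple of $2^j$. For $j\geq2$, let $U_j=\{x:n_{j-1}\leq|x|\leq8n_j\}$. We consider two families in $U_j$.
\begin{itemize}
\item $\mathcal A_j$ consists of the paths in $\{n_j\leq|x|\leq2n_j\}$ joining the two boundary components of this annulus.
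\item $\mathcal B_j$ consists of the connected edge sets in $U_j$ that contain a member of $O_{n_j}(0)$ and a vertex of $B_{3n_{j-1}}$.
\end{itemize}
Every path from the origin to $\Z^2\setminus B_N$ contains a member of $\mathcal A_j$ when $2n_j\leq N$. Members of $\mathcal B_j$ and $\mathcal B_{j+1}$ always meet, and a fixed path $\omega_0$ from the origin to the boundary of $B_{8n_2}$ meets every member of $\mathcal B_2$. Hence
\begin{equation}\label{eq:sandwich}
R_N\geq\lambda(\mathcal A_j)\quad(2n_j\leq N),\qquad
R_{n_j}^{1/2}\leq\lambda(\{\omega_0\})^{1/2}+\sum_{i=2}^j\lambda(\mathcal B_i)^{1/2}.
\end{equation}
Define
\[
Z_j=-2^{-j}\log\lambda(\mathcal A_j),\qquad Z_j'=2^{-j}\log\lambda(\mathcal B_j).
\]

\begin{lem}\label{lem:vector}
Let $(W_j)$ be either $(Z_j)$ or $(Z_j')$. Then $\E W_j\leq C$ and each $W_j$ is $C$-Lipschitz. Moreover, for every finite set $I$ of indices and every $\sigma$-field $\G$, the variable $Y=\sum_{j\in I}(W_j^+)^2$ satisfies
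\[
\P\big(\E[Y\mid\G]>C|I|\big)\leq e^{-|I|}.
\]
\end{lem}
\begin{proof}
The family $\mathcal A_j$ is covered by the short crossings of $[n_j,2n_j]\times[-2n_j,2n_j]$ and its three rotations. Theorem \ref{thm:general}(a) and Lemma \ref{lem:calculus}(a) give $\E Z_j\leq C$.

The family $\mathcal B_j$ is glued from the circuits $O_{2^a}(0)$ with $4^{j-1}\leq a\leq4^j$ and the long crossings of $[3\cdot2^a,16\cdot2^a]\times[0,3\cdot2^a]$ with $4^{j-1}\leq a<4^j$. Each circuit is glued from four long crossings, as in \eqref{eq:tocircuit}. Lemma \ref{lem:chain}, with $N=8n_j$ and $u=v=0$, gives $\E Z_j'\leq C$.

Let $D_1=B_{8n_1}$ and $D_i=\{8n_{i-1}\leq|x|\leq8n_i\}$ for $i\geq2$. Given a perturbation $\psi$ of the field, put $a_i=\|\nabla\psi\|_{D_i}$. Each $D_i$ is a union of at most four overlapping rectangles of aspect ratio at most $3$. By Lemma \ref{lem:averages}, the oscillation of $\psi$ on $D_i$ is at most $C2^ia_i$. So the perturbation changes $W_j$ by at most
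\[
C\sum_{i\leq j}2^{i-j}a_i.
\]
An edge lies in at most two of the $D_i$. By Young's convolution inequality, $(W_j)_{j\in I}$ is $C$-Lipschitz as a map into $\ell^2(I)$.

It follows that each $W_j$ and $\sqrt Y$ are $C$-Lipschitz, and that $\E Y\leq C|I|$. By (C), we get $\E e^{cY}\leq e^{C|I|}$. The conditional Jensen inequality gives the same bound for $\E e^{c\E[Y\mid\G]}$, and Markov's inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop:shift}
Let $(W_j)$ be either $(Z_j)$ or $(Z_j')$. Let $G_1,\dots,G_q\subseteq\{2,3,\dots\}$ be sets of $k$ consecutive integers, at mutual distance at least $3$. For $t\geq0$, let $E_a$ be the event that $W_j\leq-t$ for all $j\in G_a$. Then
\[
\P(\text{no }E_a\text{ occurs})\leq e^{-qk}+\exp\big(-q\,e^{-C_2k(1+t^2)}\big)
\]
for a constant $C_2$.
\end{prop}
\begin{proof}
Let $f_j$ be the continuous function that equals $1$ on $[4^{j-1},4^j+3]$, vanishes outside $(4^{j-2},4^{j+1})$, and is linear on the two remaining intervals. Put $\theta_j(x)=2^jf_j(\log_2|x|)$ and $\theta_j(0)=0$. Then
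\[
\theta_j\geq0,\qquad\theta_j=2^j\text{ on }U_j,\qquad\|\nabla\theta_j\|^2\leq C,
\]
where the norm is taken over all edges. If $|i-j|\geq3$, then $\theta_i$ vanishes on $U_j$, and the gradients of $\theta_i$ and $\theta_j$ have disjoint supports.

Let $T_a$ be the span of the $\theta_j$ with $j\in G_a$, and let $T=T_1\oplus\dots\oplus T_q$. Let $\G$ be generated by the coset $\varphi+T$. By Lemma \ref{lem:gibbs}, the conditional law of $\varphi$ on this coset has density $f$ proportional to $\exp(-\sum_eV(\nabla\varphi(e)))$, the sum being over the edges on which $T$ acts. The density factorizes over $T_1,\dots,T_q$, and $E_a$ depends only on the component in $T_a$. So the events $E_a$ are conditionally independent given $\G$.

Since $V''\leq c_+$, we have
\[
f(\psi)^2\leq e^{c_+\|\nabla\theta\|^2}f(\psi+\theta)f(\psi-\theta)\qquad(\theta\in T).
\]
Take square roots, integrate over an event $E$, and apply Cauchy--Schwarz. This gives, on each coset,
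\begin{equation}\label{eq:shift}
\P(\varphi\in E+\theta\mid\G)\geq e^{-c_+\|\nabla\theta\|^2}\,\P(\varphi\in E\mid\G)^2 .
\end{equation}

Apply Lemma \ref{lem:vector} with $I=\bigcup_aG_a$. Outside a $\G$-measurable event of probability at most $e^{-qk}$, at least $q/2$ of the indices $a$ satisfy
\[
\E\Big[\sum_{j\in G_a}(W_j^+)^2\,\Big|\,\G\Big]\leq Ck.
\]
Fix such a coset and such an $a$. With conditional probability at least $\frac12$, the vector $(\lceil W_j^+\rceil)_{j\in G_a}$ has squared norm at most $Ck$. There are at most $e^{Ck}$ vectors of nonnegative integers with this property, since their coordinates sum to at most $Ck$. For one of them, say $(t_j)$, the event
\[
E=\{W_j\leq t_j\text{ for all }j\in G_a\}
\]
has conditional probability at least $e^{-Ck}$. Put
\[
\theta=\pm\frac1{2\gamma}\sum_{j\in G_a}(t_j+t)\,\theta_j,
\]
with the plus sign if $W=Z'$ and the minus sign if $W=Z$. By monotonicity and homogeneity of extremal length, adding $\theta$ lowers $W_j$ by at least $t_j+t$ for every $j\in G_a$. Thus $E+\theta\subseteq E_a$.

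An edge lies in the support of at most three of the $\nabla\theta_j$, so $\|\nabla\theta\|^2\leq Ck(1+t^2)$. By \eqref{eq:shift}, $\P(E_a\mid\G)\geq e^{-Ck(1+t^2)}$. This holds for at least $q/2$ indices, and conditional independence proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gradient}}

\begin{proof}
We repeatedly use that $R_N$ is nondecreasing in $N$, that $\log n_{j+1}=4\log n_j$, and that $j$ is comparable to $\log\log n_j$.

\medskip\noindent\textbf{Part (a).} The first estimate follows from Theorem \ref{thm:general}(b), because $R_N\leq R_{B_{N+1}}(0,(N+1,0))$.

For the second, we may assume that $N$ is large and $\eta$ is small. Let $i$ be the largest index with $2n_i\leq N$, so that $2^i$ is comparable to $\sqrt{\log N}$. Let $q$ be the largest integer with
\[
2^{i-3(q-1)}>4\eta\sqrt{\log N}.
\]
Then $q\geq c\log(1/\eta)$. Also $i-3(q-1)\geq2$, because $\eta\sqrt{\log N}\geq1$. Apply Proposition \ref{prop:shift} with $W=Z$ and $k=t=1$ to the indices $i,i-3,\dots,i-3(q-1)$. Except with probability $2e^{-cq}\leq C\eta^c$, one of these indices satisfies $\log\lambda(\mathcal A_j)\geq2^j$. In that case \eqref{eq:sandwich} gives $\log R_N>\eta\sqrt{\log N}$.

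\medskip\noindent\textbf{Part (b).} For the upper bound, use part (a) with $N=n_j$ and $t=C\sqrt{\log j}$. Then apply the Borel--Cantelli lemma and monotonicity.

For the lower bound, let $i$ be large and choose $t$ with $C_2(1+t^2)=\frac12\log i$. Apply Proposition \ref{prop:shift} with $W=Z$ and $k=1$ to $q\geq i/4$ indices in $(i,2i]$ spaced by $3$. The failure probability is at most $e^{-i/4}+e^{-\sqrt i/4}$, which is summable. So almost surely, for every large $i$, some $j\in(i,2i]$ satisfies
\[
\log R_{2n_j}\geq t2^j\geq c\,2^j\sqrt{\log j}.
\]

\medskip\noindent\textbf{Part (c).} For the first assertion, use part (a) with $N=n_j$ and $\eta=j^{-C}$, where $C$ is large enough to make the probabilities summable. Then use monotonicity.

For the second, let $i$ be large and put $k=\lfloor(\log i)/(2C_2)\rfloor$. The interval $(i,2i]$ contains $q\geq i/(2k+6)$ blocks of $k$ consecutive integers at mutual distance at least $3$. Apply Proposition \ref{prop:shift} with $W=Z'$ and $t=0$. The failure probability is at most $e^{-qk}+e^{-q/\sqrt i}$, which is summable in $i$. So almost surely, for every large $i$, there is a $j\in(i,2i]$ such that
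\[
\lambda(\mathcal B_l)\leq1\qquad\text{for all }j-k<l\leq j.
\]
By Lemma \ref{lem:vector}, (C) and the Borel--Cantelli lemma, we also have $Z_l'\leq C\sqrt{\log l}$ for all large $l$, almost surely. The second inequality in \eqref{eq:sandwich} now gives, for large $i$,
\[
\log R_{n_j}\leq C\,2^{j-k}\sqrt{\log j}\leq\frac{\sqrt{\log n_j}}{(\log\log n_j)^c}.
\]

\medskip\noindent\textbf{Part (d).} By part (c), $R_N\to\infty$ almost surely, which is equivalent to recurrence. The expected number of visits to the origin before leaving $B_N$ is $\pi(0)R_N$; see \cite[Chapter 2]{LP16} for both facts. The walk cannot leave $B_{2T}$ by time $2T$. By reversibility, $P_\varphi(X_{2t}=0)$ is nonincreasing in $t$. Hence
\[
T\,P_\varphi(X_{2T}=0)\leq\sum_{t=0}^TP_\varphi(X_{2t}=0)\leq\pi(0)R_{2T},
\]
and part (b) gives the stated bound. Finally, recurrence gives $\sum_TP_\varphi(X_{2T}=0)=\infty$. So for each $\delta>0$ we have $P_\varphi(X_{2T}=0)\geq T^{-1-\delta}$ infinitely often.
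\end{proof}

\appendix
\section{Appendix}
\subsection{Elementary Facts About Averages and Gibbs States}

Call a rectangle a \textbf{box} if the numbers of vertices along its two sides differ by a factor of at most $10$. A single vertex counts as a box.

\begin{lem}\label{lem:averages}
There is an absolute constant $C$ such that, for all boxes $A\subseteq A'$ and all $\psi$,
\[
|\overline\psi_A-\overline\psi_{A'}|\leq C\big(1+\log(|A'|/|A|)\big)^{1/2}\,\|\nabla\psi\|_{A'}.
\]
In particular, the oscillation of $\psi$ on $A'$ is at most $C(1+\log|A'|)^{1/2}\|\nabla\psi\|_{A'}$.
\end{lem}
\begin{proof}
Fix $x\in A$, and let $a$ be the number of vertices along the longer side of $A$. Put $A_{-1}=A$ and $A_j=A'\cap(x+B_{2^ja})$ for $j\geq0$. Let $J\geq0$ be the first index with $A_J=A'$. Then $J\leq C(1+\log(|A'|/|A|))$. For $-1\leq j\leq J$, the numbers of vertices along both sides of $A_j$ are comparable to $2^ja$. The $\ell^1$ Poincar\'e inequality on a rectangle gives
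\[
|\overline\psi_{A_{j-1}}-\overline\psi_{A_j}|\leq\frac{C}{2^ja}\sum_{e\subseteq A_j}|\nabla\psi(e)|\qquad(0\leq j\leq J).
\]
Summing over $j$, we obtain
\[
|\overline\psi_A-\overline\psi_{A'}|\leq C\sum_{e\subseteq A'}\frac{|\nabla\psi(e)|}{a+\operatorname{dist}(e,x)}.
\]
Since $\sum_{e\subseteq A'}(a+\operatorname{dist}(e,x))^{-2}\leq C(1+J)$, Cauchy--Schwarz gives the first assertion. For the second, take $A$ to be a vertex.
\end{proof}

\begin{lem}\label{lem:gibbs}
Gradient fields exist and are admissible potentials with $\kappa=1/c_-$. Let $T$ be a finite-dimensional space of finitely supported functions vanishing at the origin. Given the coset $\varphi+T$, the field has density proportional to $\exp(-\sum_eV(\nabla\varphi(e)))$ on that coset. The sum may be taken over the edges of any box containing the supports of these functions and their neighbors.
\end{lem}
\begin{proof}
On a torus, the fields vanishing at the origin form a Euclidean space with norm $\|\nabla\psi\|$. The Hessian of the energy is at least $c_-$ in this norm. The Bakry--\'Emery criterion and Herbst's argument \cite[Chapter 5]{Le01} give the inequality in (C), with $\kappa=1/c_-$, for all Lipschitz functions on this space. An $L$-Lipschitz function in the sense of Section \ref{sec:prelim} defines an $L$-Lipschitz function on every sufficiently large torus.

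The torus fields are centered because $V$ is even, so these bounds give tightness. They also give uniform integrability of Lipschitz functions, and therefore (C) passes to the limit. Property (S) is inherited from the symmetries of the torus and the evenness of $V$.

Choose $M$ so that the functions in $T$ are supported in $B_M$. On a large torus, condition on the increments along the edges with no endpoint in $B_M$. The remaining increments range over an affine space directed by the gradients of the functions supported in $B_M$, and their density is proportional to $\exp(-\sum_eV(\nabla\varphi(e)))$. This conditional law depends continuously on finitely many of the conditioned increments, so it is preserved in the limit. Conditioning further on the coset of $T$ gives the last assertion.
\end{proof}

\end{document}
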